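# A short proof of super-approximation for SL₂×SL₂ and ASL₂

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tang and Zhang proved that finitely generated Zariski-dense subgroups of SL₂(ℤ)×SL₂(ℤ) and SL₂(ℤ)⋉ℤ² give expanders modulo all integers. We deduce this from the case of a single SL₂, using only linear algebra and an elementary character estimate. In a separate section we derive that case from expansion modulo square-free integers, allowing denominators.

## 1. Introduction

Let $G$ be a finite group with a symmetric generating multiset $S$. Its *spectral gap* is $\gamma(G)=1-\lambda$, where $\lambda$ is the largest eigenvalue of $T=\mathbb E_{s\in S}\,s$ in a nontrivial irreducible representation. We put $\gamma(\{1\})=2$. Quotients of $G$ carry the image of $S$, so their gaps are at least $\gamma(G)$.

Let $\Lambda$ be $\mathrm{SL}_2\times \mathrm{SL}_2$ or $\mathrm{ASL}_2=\mathrm{SL}_2\ltimes\mathbb G_a^2$. Write $\Lambda_q=\Lambda(\mathbb Z/q)$, and write $\Gamma_q$ for the image of a group $\Gamma$ modulo $q$.

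**Theorem 1** (Tang–Zhang [TZ]). *Let $S\subset\Lambda(\mathbb Z)$ be a finite symmetric set generating a Zariski-dense subgroup $\Gamma$. Then $\inf_{q\ge1}\gamma(\Gamma_q)>0$.*

### Previous work

Expansion modulo primes for $\mathrm{SL}_2$ is due to Bourgain and Gamburd [BG]. Square-free moduli were treated by Bourgain, Gamburd and Sarnak [BGS] for $\mathrm{SL}_2$, and by Salehi Golsefidy and Varjú [SGV] for perfect groups. Salehi Golsefidy [SG] extended this to bounded powers of square-free integers. Arbitrary moduli were treated by Bourgain and Varjú [BV] for $\mathrm{SL}_d$, and by He and de Saxcé [HS] for simple groups.

The only earlier proof of Theorem 1 that I know is the one in [TZ]. It runs the Bourgain–Gamburd method in $\Lambda_q$. It uses a sum-product theorem for quotients of rings of algebraic integers, the theorem of [SG], an effective Bézout identity, and an iterated gluing argument based on approximate homomorphisms. Its authors observe that [BV] can replace the sum-product step, but the gluing argument remains. They ask whether the gap of the product can be bounded by the gaps of its projections, for every modulus.

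### What is new

We answer this question, and its affine analogue.

**Theorem 2.** *Let $G=\langle S\rangle$ have index at most $I$ in $\Lambda_q$. Suppose that the projection of $G$ to each factor $\mathrm{SL}_2(\mathbb Z/q)$ has gap at least $\gamma\in(0,1]$. Then*
$$\gamma(G)\ge c(I)\,\gamma^2/|S|,$$
*where $c(I)>0$ depends only on $I$.*

For prime $q$, results of this kind are due to Lindenstrauss and Varjú [LV] in the affine case, and to Salehi Golsefidy and Srinivas [SGS] in the product case.

Our proof of Theorem 2 (§§2–4) is self-contained and treats both groups at once. It uses no random walks and no additive combinatorics. Theorem 1 follows immediately from it and two published results:

* **Strong approximation** [N, Theorem 5.4]. If $\Gamma\subset\Lambda(\mathbb Z[1/q_0])$ is finitely generated and Zariski dense, then $[\Lambda_q:\Gamma_q]$ is bounded for $q$ coprime to $q_0$. The same holds for $\mathrm{SL}_2$.
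* **The one-factor theorem** [BV, Theorem 1, $d=2$]. The statement of Theorem 1 holds for $\mathrm{SL}_2(\mathbb Z)$.

**The proof of Theorem 1 is complete at the end of §4.** Section 5 is optional. It shows that the one-factor theorem can be replaced by its square-free case, with no further sum-product theorem and no equidistribution theorem on tori. This also recovers the extension in [TZ] to groups with denominators.

### Conventions

Representations are unitary and finite-dimensional. The *normalised character* of $\rho$ is $\tau=\operatorname{tr}\rho/\dim\rho$. We write $\|\cdot\|_2$ for the Hilbert–Schmidt norm of an operator, and $\omega(q)$ for the number of primes dividing $q$.

For a vector $x$, put $\delta(x)=\max_{s\in S}\|sx-x\|$. If $x_0$ is the component of $x$ orthogonal to the invariant vectors, then
$$\gamma(G)\|x_0\|^2\le\langle(1-T)x,x\rangle=\tfrac12\mathbb E_s\|sx-x\|^2 .$$
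Hence
$$\|gx-x\|\le\sqrt{2/\gamma(G)}\;\delta(x)\qquad(g\in G).\tag{1}$$

## 2. Lifting a spectral gap

**Proposition 3.** *For every integer $k\ge1$ and every $B\ge1$ there is $c>0$ with the following property. Let $N$ be a normal subgroup of a finite group $G=\langle S\rangle$. Suppose that $G/N$ and $G/C_G(N)$ have gap at least $\gamma\in(0,1]$. Let $(\rho,V)$ be a nontrivial irreducible representation of $G$ with*
$$\sum_{n\in\rho(N)}|\tau(n)|^k\le B .$$
*Then $\delta(v)\ge c\gamma$ for every unit vector $v\in V$.*

The idea is as follows. After a small correction, an almost invariant vector has a sparse $N$-orbit (Step 1), and its whole $G$-orbit lies close to that $N$-orbit (Step 2). This is impossible, because the $G$-orbit is connected by short steps (Step 3).

We take absolute values of operators, where [LV] takes absolute values of Fourier transforms. We need the Araki–Yamagami inequality [AY]. With $|A|=(A^*A)^{1/2}$, it says
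$$\big\||A|-|A'|\big\|_2^2+\big\||A^*|-|A'^*|\big\|_2^2\le2\|A-A'\|_2^2.\tag{2}$$
To prove it, let $X,Y$ be Hermitian, with orthonormal eigenbases $e_i,f_j$ and eigenvalues $\alpha_i,\beta_j$. Then $\|X-Y\|_2^2=\sum(\alpha_i-\beta_j)^2|\langle e_i,f_j\rangle|^2$, so $\||X|-|Y|\|_2\le\|X-Y\|_2$. Apply this to $\begin{pmatrix}0&A^*\\A&0\end{pmatrix}$ and the corresponding matrix for $A'$.

*Proof of Proposition 3.* Replace $G,N$ by $\rho(G),\rho(N)$. This preserves the hypotheses.

For a vector $x$ in any representation $H$ of $G$, define
$$A_x:\ell^2(N)\to H,\quad A_xe_n=|N|^{-1/2}\,nx,\qquad P_x=|A_x|,\qquad Q_x=|A_x^*|.$$
The map $x\mapsto A_x$ is a linear isometry from $H$ onto the space of $N$-equivariant operators $\ell^2(N)\to H$. Put $c_ge_n=e_{gng^{-1}}$. Then $A_{gx}=gA_xc_g^{-1}$, so
$$P_{gx}=c_gP_xc_g^{-1},\qquad Q_{gx}=gQ_xg^{-1}.$$
Thus $P_x$ is a vector in a representation of $G/C_G(N)$. The operator $Q_x$ lies in the commutant of $N$, which is a representation of $G/N$. By (2) and (1),
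$$\|P_{gx}-P_x\|_2,\ \ \|Q_{gx}-Q_x\|_2\ \le\ 2\gamma^{-1/2}\delta(x)\qquad(g\in G).\tag{3}$$

Put $\eta=(10\cdot16^kB)^{-1}$, and choose an integer $\ell$ with $B(1-\eta^2/4)^\ell<1/4$. Let $c$ be sufficiently small in terms of $k,\ell,\eta$. Suppose that a unit vector $v$ has $\delta(v)<c\gamma$.

**Step 1: a nearby vector has a sparse $N$-orbit.** Write $A_v=UP_v$ for the polar decomposition, and let $R=\mathbb E_{g\in G}P_{gv}$. Both $U$ and $R$ are $N$-equivariant, so $UR=A_u$ for some $u\in V$. By (3),
$$\|u-v\|=\|U(R-P_v)\|_2\le2c\sqrt\gamma,\qquad\text{so}\qquad\delta(u)\le5c\sqrt\gamma .$$
Since $\mathbb E_g(P_{gv}-R)^2\ge0$, we have
$$A_u^*A_u\le R^2\le\mathbb E_g\,A_{gv}^*A_{gv}.$$
By Schur's lemma, $\mathbb E_g\langle ngv,gv\rangle=\tau(n)$. The last inequality therefore says that
$$\big(\langle nu,mu\rangle\big)_{m,n\in N}\le\big(\tau(m^{-1}n)\big)_{m,n\in N}$$
as positive semidefinite matrices. In particular $\|u\|\le1$.

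Such an inequality is preserved by tensor powers, and hence by entrywise powers. So the Gram matrix of the vectors $(nu)^{\otimes k}$ is at most $(\tau(m^{-1}n)^k)$. The latter has operator norm at most $B$, because its absolute row sums are at most $B$. Testing against $w^{\otimes k}$ gives
$$\sum_{n\in N}|\langle nu,w\rangle|^{2k}\le B\qquad(\|w\|\le1).\tag{4}$$

**Step 2: every point of $Gu$ is within $\eta$ of $Nu$.** Let
$$x=u^{\otimes k}\otimes\Big(\frac{u\oplus1}{\sqrt2}\Big)^{\otimes\ell}\in V^{\otimes k}\otimes(V\oplus\mathbb C)^{\otimes\ell},$$
where $G$ acts trivially on $\mathbb C$. Then $\|x\|\ge(1-2c)^{k+\ell}$ and $\delta(x)\le5(k+\ell)c\sqrt\gamma$. For small $c$ and every $g\in G$, (3) gives
$$\operatorname{tr}(Q_xQ_{gx})=\|x\|^2-\tfrac12\|Q_x-Q_{gx}\|_2^2\ge\tfrac12 .$$
The operator $Q_xQ_{gx}$ has rank at most $|N|$. By Cauchy–Schwarz,
$$\tfrac14\le|N|\operatorname{tr}(Q_x^2Q_{gx}^2)=\sum_{n\in N}|\langle nx,gx\rangle|^2=\sum_{n\in N}|\langle nu,gu\rangle|^{2k}\Big|\frac{1+\langle nu,gu\rangle}2\Big|^{2\ell}.$$
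Also
$$\Big|\frac{1+\langle nu,gu\rangle}2\Big|^2\le\frac{1+\operatorname{Re}\langle nu,gu\rangle}2\le1-\frac{\|nu-gu\|^2}4 .$$
By (4) and the choice of $\ell$, some $n\in N$ satisfies $\|nu-gu\|<\eta$.

**Step 3: connectedness.** For small $c$ we have $\|u\|^2\ge3/4$ and $\delta(u)\le\eta$. Since $\mathbb E_g\,gu=0$, some $g$ satisfies $\|gu-u\|^2\ge2\|u\|^2>1$. Write $g=s_1\cdots s_r$ with $s_i\in S$. The numbers $\|s_1\cdots s_iu-u\|$ start at $0$ and change by at most $\eta$ at each step. By Step 2, every point of $[0,\frac12]$ is therefore within $2\eta$ of $\|nu-u\|$ for some $n\in N$.

Each such $n$ has $\|nu-u\|\le1$, so $\operatorname{Re}\langle nu,u\rangle\ge1/4$. By (4) there are at most $16^kB$ such elements. Hence $\frac12\le4\eta\cdot16^kB=\frac25$, a contradiction. ∎

## 3. Character sums

Call an irreducible representation of $\mathrm{SL}_2(\mathbb Z/q)$, or of a subgroup, *primitive* if it does not factor through reduction modulo a proper divisor of $q$. Implied constants in this section are absolute.

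We use the following orbit bound.

**(O)** *If $X\in M_2(\mathbb Z/p^t)$ is non-scalar modulo $p$, then it has $\gg p^{2t}$ conjugates under $\mathrm{SL}_2(\mathbb Z/p^t)$, even when counted up to adding scalars.*

Indeed, $X$ has a cyclic vector, so its commutant is spanned by $1$ and $X$. Its $\mathrm{GL}_2$-orbit therefore has size $\gg p^{2t}$. The subgroup generated by $\mathrm{SL}_2$ and the invertible scalars has index at most $4$. Finally, if two conjugates differ by a scalar $b$, then taking traces gives $2b=0$.

**Lemma 4.** *Let $\rho$ be a primitive representation of $\mathrm{SL}_2(\mathbb Z/p^m)$, $m\ge1$. Then $\dim\rho\ge p^m/8$. If $p^{m-j}$ is the largest divisor of $p^m$ modulo which $g$ is scalar, then $|\tau(g)|\ll p^{-j/8}$.*

*Proof.* Let $L_t$ be the kernel of reduction modulo $p^{m-t}$, so that $|L_t|\le p^{3t}$. Let $h=\begin{pmatrix}1&1\\0&1\end{pmatrix}$. The conjugates of $h^{p^{m-1}}$ generate $L_1$, so $\rho(h)$ has an eigenvalue $\zeta$ of order $p^m$. For each unit $a$, the element $h$ is conjugate to $h^{a^2}$, so $\zeta^{a^2}$ is also an eigenvalue. This gives $\dim\rho\ge\varphi(p^m)/4\ge p^m/8$.

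Now let $j\ge1$. By (O), the conjugacy class of $g$ has $\gg p^{2j}$ elements. By orthogonality, $\sum_x|\tau(x)|^2\le p^{3m}/(\dim\rho)^2\ll p^m$. Hence
$$|\tau(g)|^2\ll p^{m-2j}.\tag{5}$$
This settles the case $m=1$.

For $m\ge2$, put $t=\min(j,\lfloor m/2\rfloor)$. The group $L_t=\{1+p^{m-t}Y:Y\in\mathfrak{sl}_2(\mathbb Z/p^t)\}$ is abelian. Its characters are $Y\mapsto\exp(2\pi i\operatorname{tr}(XY)/p^t)$, with $X\in M_2(\mathbb Z/p^t)$ taken modulo scalars. By Clifford's theorem, $\tau|_{L_t}$ is the average of one orbit of these characters. By primitivity the corresponding $X$ are non-scalar modulo $p$. So (O) and Parseval's identity give $\mathbb E_{L_t}|\tau|^2\ll p^{-2t}$.

Since $|\tau|^2$ is the normalised character of $\rho\otimes\bar\rho$, its average on any coset of $L_t$ is at most its average on $L_t$. The class of $g$ lies in $gL_j$, which is a union of such cosets. Therefore
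$$|\tau(g)|^2\ll p^{-2j}p^{3j}p^{-2t}=p^{j-2t}.\tag{6}$$
If $t=j$, we are done. Otherwise $j\ge2$ and $2t\ge m-1$. Multiplying (5) and (6) then gives $|\tau(g)|^4\ll p^{1-j}\le p^{-j/2}$. ∎

At most $4p^{3j}$ elements $g$ have a given value of $j$. So the non-scalar elements contribute $O(p^{-2})$ to $\sum_g|\tau(g)|^{40}$. Multiplying over primes, we find that every primitive representation of $\mathrm{SL}_2(\mathbb Z/q)$ satisfies
$$\dim\rho\ge8^{-\omega(q)}q,\qquad\sum_{g\in \mathrm{SL}_2(\mathbb Z/q)}|\tau(g)|^{40}\ll|Z|.\tag{7}$$
Here $Z$ is the subgroup of scalar matrices. Its elements square to $1$, and $|Z|\le2^{\omega(q)+1}$.

**Lemma 5.** *Let $(H,M)$ be one of the following pairs of groups over $\mathbb Z/q$:*
$$(\mathrm{SL}_2,\ \mathrm{SL}_2),\qquad(\mathrm{SL}_2\times \mathrm{SL}_2,\ 1\times \mathrm{SL}_2),\qquad(\mathrm{ASL}_2,\ \text{translations}).$$
*Let $G\le H$ have index at most $I$, and let $N\le G\cap M$. Then every irreducible representation $\rho$ of $G$ satisfies $\sum_{n\in\rho(N)}|\tau(n)|^{40}\ll I^{40}$.*

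*Proof.* First let $G=H$ and $N=M$.

For the first pair, replace $q$ by a divisor so that $\rho$ is primitive. The group $Z$ acts by $\pm1$, so $|\ker\rho|\ge|Z|/2$, and the claim follows from (7). The second pair reduces to the first on writing $\rho=\rho_1\otimes\rho_2$.

For the third pair, $\tau|_M$ is the average of an $\mathrm{SL}_2$-orbit $O$ of characters of $(\mathbb Z/q)^2$. Such an orbit consists of all characters of some exact order $r$. Parseval's identity gives
$$\sum_{n\in\rho(M)}|\tau(n)|^2=r^2/|O|=\prod_{p\mid r}(1-p^{-2})^{-1}<2 .$$

In general, choose an irreducible constituent $\tilde\rho$ of $\operatorname{Ind}_G^H\rho$, with normalised character $\tilde\tau$. Then $\rho\subset\tilde\rho|_G$ and $\dim\tilde\rho\le I\dim\rho$. The quantity $\mathbb E_N|\operatorname{tr}\rho|^{40}=\dim\operatorname{End}_N(\rho^{\otimes20})$ can only increase when $\rho$ is replaced by $\tilde\rho$. Hence
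$$\mathbb E_N|\tau|^{40}\le I^{40}\,\mathbb E_N|\tilde\tau|^{40}.\tag{8}$$
Multiply by $|\rho(N)|\le|\tilde\rho(N)|$, and use $\tilde\rho(N)\subset\tilde\rho(M)$. ∎

## 4. Proofs of Theorems 2 and 1

*Proof of Theorem 2.* Take $N=G\cap M$, with $M$ as in Lemma 5. In the product case, $G/N$ is the first projection of $G$, and $G/C_G(N)$ is a quotient of the second. In the affine case, both are quotients of the linear part of $G$.

By Lemma 5, Proposition 3 applies to every nontrivial irreducible representation of $G$, with $k=40$ and $B=O(I^{40})$. If $v$ is a unit eigenvector of $T$ in such a representation, with eigenvalue $\lambda$, then
$$1-\lambda=\tfrac12\mathbb E_s\|sv-v\|^2\ge\frac{\delta(v)^2}{2|S|}\ge\frac{c^2\gamma^2}{2|S|}.\qquad∎$$

*Proof of Theorem 1.* The projections of $\Gamma$ to $\mathrm{SL}_2(\mathbb Z)$ are Zariski dense. By the one-factor theorem, their gaps modulo $q$ are bounded below. By strong approximation, $[\Lambda_q:\Gamma_q]$ is bounded. Apply Theorem 2. ∎

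## 5. Supplement: removing the one-factor theorem

**Theorem 6.** *Let $\Lambda$ be $\mathrm{SL}_2$, $\mathrm{SL}_2\times \mathrm{SL}_2$ or $\mathrm{ASL}_2$. Let $S\subset\Lambda(\mathbb Z[1/q_0])$ be a finite symmetric set generating a Zariski-dense subgroup $\Gamma$. Then $\inf_{(q,q_0)=1}\gamma(\Gamma_q)>0$.*

By Theorem 2 and strong approximation, it suffices to treat $\mathrm{SL}_2$. We use three further published results.

* **Square-free moduli** ([SGV, Theorem 1]; [BGS] for $q_0=1$). The statement for $\mathrm{SL}_2$ holds when $q$ is restricted to square-free integers.
* **Tripling** [H, Lemma 2.2]. If $A$ is a finite symmetric subset of a group and $l\ge3$, then $|A^l|\le(|A^3|/|A|)^{l-2}|A|$.
* **Balog–Szemerédi–Gowers** [V, Lemma 15]. Let $\sigma$ be a probability measure on a finite group with $\|\sigma*\sigma\|_2>\|\sigma\|_2/K$, where $K>2$. Then there is a nonempty symmetric set $A$ with $|A|\ll K^C\|\sigma\|_2^{-2}$, with $|A^3|\ll K^C|A|$, and with $\check\sigma*\sigma\gg K^{-C}/|A|$ on $A$. Here $\check\sigma(g)=\sigma(g^{-1})$, and all constants are absolute.

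We may assume $1\in S$. Let $\mu^n$ be the law of the random walk after $n$ steps, or its image in a quotient. All moduli are coprime to $q_0$, and constants may now depend on $S$. We freely use the fact that $C^{\omega(q)}$ and the number of divisors of $q$ are $q^{o(1)}$.

If $M$ is cube-free, the kernel of $\Gamma_M\to\Gamma_{\operatorname{rad}M}$ is abelian. Proposition 3 and Lemma 5, applied to this kernel, extend the uniform gap from square-free to cube-free moduli. Thus there is $C_0$ such that
$$\max_x\mu^n\{g\equiv x\bmod M\}\ll M^{-3}\qquad(M\text{ cube-free},\ n\ge C_0\log M).\tag{9}$$

For general $q$, let $q'$ be the least divisor of $q$ with $q\mid q'^2$. Let $N$ be the abelian kernel of $\Gamma_q\to\Gamma_{q'}$. We show that the walk does not concentrate on a transversal of $N$. This will let us pass from $q$ to $q/q'\le\sqrt q$ with almost no loss of gap.

**Lemma 7.** *There is $\kappa>0$ with the following property. If $X,Y\in M_2(\mathbb Z/M)$ are non-scalar modulo every prime factor of $M$, and $n\ge\log M$, then*
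$$\mu^n\{g:\ gXg^{-1}\text{ commutes with }Y\}\ll M^{-\kappa}.$$
*In particular, each value of $gXg^{-1}$, and each value of $g\bmod M$, has probability $\ll M^{-\kappa}$.*

*Proof.* We may assume that $M$ is large. Let $W=M_2(\mathbb Z)/\mathbb Z\cdot1\cong\mathbb Z^3$. Consider the lattice $L$ of those $\Theta\in\operatorname{End}W\cong\mathbb Z^9$ for which $\Theta X$ commutes with $Y$ modulo $M$. Its index is at least $M$, because $\Theta X$ ranges over all of $W/MW$ and $Y$ is non-scalar modulo every prime factor of $M$.

Let $b$ be a power of $q_0$ that clears the denominators of $\operatorname{Ad}S$. For a word $g$ of length $m\ge1$, the vector $b^m\operatorname{Ad}g\in\mathbb Z^9$ has norm at most $C^m$. Choose $m\asymp\log M$ with $m\le\log M$ and $C^{9m}<M$. By Hadamard's inequality, the vectors of this form that lie in $L$ span a proper subspace. So they are annihilated by a primitive integral linear form $F$.

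Choose a prime $p\nmid6q_0$ with $p\asymp e^{m/C_0}$ and $p\le e^{m/C_0}$. The adjoint representation of $\mathrm{SL}_2(\mathbb F_p)$ is absolutely irreducible. Hence the quadratic polynomial $F(\operatorname{Ad}g)$ does not vanish identically on $\mathrm{SL}_2(\mathbb F_p)$, and it has $O(p^2)$ zeros there. By (9), our event has $\mu^m$-probability $O(1/p)$. For $n>m$, condition on the rightmost $n-m$ factors. This only replaces $X$ by a conjugate. ∎

**Lemma 8.** *There is $\varepsilon>0$ with the following property. Suppose $q>1/\varepsilon$, $\operatorname{rad}q\le q^{9/10}$ and $n\ge\varepsilon^{-1}\log q$. If $A\subset\Gamma_q$ is symmetric and $\mu^n(A)\ge q^{-\varepsilon}$, then $|A^3|>q^\varepsilon|A\bmod q'|$.*

*Proof.* Suppose there is a sequence of counterexamples with $\varepsilon\to0$. Write $\lesssim$ for inequality up to a factor $q^{o(1)}$. By tripling, $|A^C|\lesssim|A|$ for each fixed $C$.

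For $Q\mid q$, let $\Gamma(Q)$ be the kernel of $\Gamma_q\to\Gamma_Q$. Then
$$|A^C\cap\Gamma(Q)|\cdot|A\bmod Q|\le|A^{C+1}|\lesssim|A|.\tag{10}$$
Call $Q$ *thin* if $|A^C\cap\Gamma(Q)|\lesssim1$ for each fixed $C$. By (10), $q'$ is thin.

Fix $\theta=2^{-J}<\kappa/120$, and put
$$d=\gcd\Big(q,\ 2\prod_{p^m\|q}p^{\lceil\theta m\rceil}\Big),\qquad Q_i=\gcd(q,d^{2^i}).$$

*Step 1: $d=Q_0$ is thin.* The modulus $Q_J=q$ is thin. We assume that $Q_{i+1}$ is thin and prove that $Q_i$ is thin.

For $y\in\Gamma_q$, let $D$ be the largest divisor of $q$ modulo which $y$ is scalar, and put $e(y)=q/D$. Then $y=a+DX$, with $a$ scalar and $X$ non-scalar modulo each prime factor of $e(y)$. By Lemma 7,
$$|\{gyg^{-1}:g\in A\}|\gtrsim e(y)^\kappa.\tag{11}$$

Now let $y\in A^C\cap\Gamma(Q_i)$. For $g\in A$, put $z=gyg^{-1}$, $Z=gXg^{-1}$ and $y_g=yzy^{-1}z^{-1}$. Then
$$y_g-1=D^2(XZ-ZX)(zy)^{-1},$$
so $y_g\in\Gamma(Q_{i+1})$. Thinness and (11) give $e(y_g)\lesssim1$, uniformly in $y$ and $g$.

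Modulo $M=q/e(y_g)$, the element $y_g$ is a scalar $b$ with $b^2=1$. Since $y_g\equiv1\bmod d$, we have $\gcd(b+1,M)\mid2$. Hence $2(y_g-1)\equiv0\bmod M$.

Put $E=q/\gcd(q,D^2)$, a divisor of $e(y)$. We have shown that, for every $g\in A$, the matrices $X$ and $gXg^{-1}$ commute modulo some divisor of $E$ of size $\gtrsim E$. Summing Lemma 7 over these divisors gives $1\lesssim\mu^n(A)\lesssim E^{-\kappa}$. So $E\lesssim1$.

All conjugates of $y$ agree modulo $D$. They therefore lie in at most $(q'/\gcd(q',D))^4\le E^4$ classes modulo $q'$. Since $q'$ is thin, (11) gives $e(y)\lesssim1$. There are $\lesssim1$ matrices $y$ of determinant $1$ satisfying this bound. So $Q_i$ is thin.

*Step 2: an upper bound for $|A|$.* Write $q=R_1q_2$, where $R_1$ is the product of the primes dividing $q$ exactly once. Put $R_2=\operatorname{rad}q_2$, and note that $q_2\ge q^{1/10}$. By (9) and Step 1,
$$(R_1R_2^2)^3\lesssim|A|\lesssim d^3\lesssim(R_1R_2q^\theta)^3 .$$
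Hence $R_2\lesssim q^\theta$. With $d_2=\gcd(d,q_2)$, this gives
$$|A|\lesssim R_1^3q^{6\theta},\qquad d_2\lesssim q^{2\theta}.\tag{12}$$

*Step 3: a lower bound for $|A|$.* By (9) and the pigeonhole principle, $A^2\cap\Gamma(d_2)$ has $\gtrsim(R_1/d_2)^3$ residues modulo $R_1$. For $t\mid R_1$, only $\lesssim t^3$ elements of $\mathrm{SL}_2(\mathbb Z/R_1)$ are scalar modulo $R_1/t$. So there are $y_0\in A^2\cap\Gamma(d_2)$ and $t\mid R_1$, with $t\gtrsim R_1q^{-2\theta}$, such that $y_0$ is non-scalar modulo every prime factor of $t$.

Using group commutators, form the words
$$y_i=[y_{i-1},\,g_iy_{i-1}g_i^{-1}]\quad(1\le i\le J),\qquad w=g_0y_Jg_0^{-1}.$$
First let $g_0,\dots,g_J$ be independent and uniform in $\mathrm{SL}_2(\mathbb F_p)$, where $p\mid t$. A non-scalar $y$ has $\gg p^2$ conjugates $z$. Those with $zyz^{-1}=\pm y$ lie in at most two cosets of its centraliser, which has size $O(p)$. Hence $w$ is scalar with probability $O_J(1/p)$.

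By Lemma 4, $|\mathbb E\,\tau(w)|\ll_Jp^{-1/8}$ for every nontrivial irreducible representation. The law of $w$ is invariant under conjugation. By Fourier inversion, a product of $24$ independent copies of $w$ takes each value with probability $O_J(p^{-3})$. With uniform variables modulo $t$, this product therefore takes each value with probability $\lesssim t^{-3}$.

By (9), all $24(J+1)$ variables lie in $A\bmod t$ with probability $\gtrsim1$. So substituting elements of $A$ for the variables gives $\gtrsim t^3$ distinct elements of $A^{O_J(1)}$. All of them lie in $\Gamma(q_2)$, because $y_i\equiv1$ modulo $\gcd(q_2,d_2^{2^i})$. Lemma 7 gives $|A\bmod q_2|\gtrsim q_2^\kappa$. By (10),
$$|A|\gtrsim t^3q_2^\kappa\gtrsim R_1^3q^{\kappa/10-6\theta}.$$
This contradicts (12), since $\theta<\kappa/120$. ∎

For a nonnegative measure $\nu$ on $\Gamma_q$, let
$$\Phi(\nu)=\sum_{X\in\Gamma_q/N}\ \max_{g\in X}\nu(g)$$
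be the largest mass of a transversal of $N$. The function $\Phi$ is subadditive and invariant under translation on both sides. The next proof adapts the flattening argument of [BG].

**Lemma 9.** *There are $\eta,C_1>0$ such that, for every large $q$ with $\operatorname{rad}q\le q^{9/10}$, some $n\le C_1\log q$ satisfies $\Phi(\mu^n)\ll q^{-\eta}$.*

*Proof.* Take $\eta$ small in terms of the $\varepsilon$ of Lemma 8. For $\nu$ of mass at most $1$, let $\nu^\circ$ be its restriction to the $\lfloor q^\eta\rfloor$ heaviest points of each coset of $N$ (the whole coset, if it has fewer points). Then $\Phi(\nu-\nu^\circ)\le q^{-\eta}$. Define
$$n_i=2^i\lceil\varepsilon^{-1}\log q\rceil,\qquad\nu_0=(\mu^{n_0})^\circ,\qquad\nu_{i+1}=(\nu_i*\nu_i)^\circ .$$
Then $\nu_i\le\mu^{n_i}$, and
$$\Phi(\mu^{n_{i+1}}-\nu_{i+1})\le2\,\Phi(\mu^{n_i}-\nu_i)+q^{-\eta}.$$
So $\Phi(\mu^{n_i})\le\|\nu_i\|_1+2^{i+1}q^{-\eta}$. It suffices to find $i=O(1/\eta)$ with $\|\nu_i\|_1<q^{-\eta}$.

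Suppose $\|\nu_i\|_1\ge q^{-\eta}$, and put $\sigma=\nu_i/\|\nu_i\|_1$. We claim that $\|\sigma*\sigma\|_2\le q^{-\eta}\|\sigma\|_2$. If not, let $A$ be given by the Balog–Szemerédi–Gowers lemma with $K=q^\eta$. Since $\sigma\le q^\eta\mu^{n_i}$, we have $\mu^{2n_i}(A)\ge q^{-O(\eta)}$. By Cauchy–Schwarz, each coset of $N$ has $\check\sigma*\sigma$-mass at most
$$\sum_{X\in\Gamma_q/N}\sigma(X)^2\le q^\eta\|\sigma\|_2^2\le q^{O(\eta)}/|A|.$$
So each coset contains at most $q^{O(\eta)}$ points of $A$. Hence $|A^3|\le q^{O(\eta)}|A\bmod q'|$, contrary to Lemma 8.

Thus $\|\nu_{i+1}\|_2\le q^{-\eta}\|\nu_i\|_2$ as long as $\|\nu_i\|_1\ge q^{-\eta}$. Since $\|\nu_i\|_1\le q^{3/2}\|\nu_i\|_2$, this can continue for only $O(1/\eta)$ steps. ∎

*Proof of Theorem 6.* Let $q$ be large, and write $\gamma_q=\gamma(\Gamma_q)$. Let $f$ be a unit eigenvector of $T$ with eigenvalue $\lambda=1-\gamma_q$, in a nontrivial irreducible representation $(\rho,V)$ of $\Gamma_q$.

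If $\rho$ is not primitive, then $\gamma_q=\gamma_M$ for a proper divisor $M$ of $q$. So assume that $\rho$ is primitive. The representation $\tilde\rho$ in the proof of Lemma 5 is then also primitive. By (7) and (8),
$$\dim\rho\ge q^{1-o(1)},\qquad\sum_{x\in N}|\tau(x)|^{40}\le q^{o(1)}.\tag{13}$$

*Case 1: $\operatorname{rad}q>q^{9/10}$.* We use the multiplicity argument of Sarnak and Xue [SX]. Take $n=\lceil C_0\log q\rceil$ and compute the trace of $T^{2n}$ on $\ell^2(\Gamma_q)$. By (9),
$$\lambda^{2n}\dim\rho\le|\Gamma_q|\,\mu^{2n}\{g\equiv1\bmod q\}\ll(q/\operatorname{rad}q)^3\le q^{3/10}.$$
By (13), $\gamma_q$ is bounded below by a positive constant.

*Case 2: $\operatorname{rad}q\le q^{9/10}$.* By Clifford's theorem, $V=\bigoplus_{\xi\in O}V_\xi$, where $O$ is one orbit of characters of $N$. The action on $O$ factors through $\Gamma_r$, where $r=q/q'\le\sqrt q$.

Put $F(\xi)=\|f_\xi\|$. Let $a=|O|^{-1/2}\sum_\xi F(\xi)$ be the norm of the constant component of $F\in\ell^2(O)$. Then
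$$\lambda=\langle Tf,f\rangle\le\langle TF,F\rangle\le a^2+(1-\gamma_r)(1-a^2),$$
that is,
$$\gamma_q\ge(1-a^2)\gamma_r.\tag{14}$$

To bound $a$, choose $u_\xi\in V_\xi$ of norm $|O|^{-1/2}$ in the direction of $f_\xi$, with arbitrary direction if $f_\xi=0$. Put $u=\sum u_\xi$. Then $\langle u,f\rangle=a$, and $\langle xu,u\rangle=\tau(x)$ for $x\in N$.

Take $n$ from Lemma 9. Choose a coset of $N$ according to $\mu^n$. Then choose $g,h$ independently from $\mu^n$ conditioned on that coset. Each value of $h^{-1}g\in N$ has probability at most $\Phi(\mu^n)$. By Jensen's inequality, Hölder's inequality and (13),
$$a^2\lambda^{2n}=|\langle T^nu,f\rangle|^2\le\|T^nu\|^2\le\mathbb E\,\tau(h^{-1}g)\le\Big(\Phi(\mu^n)\sum_{x\in N}|\tau(x)|^{40}\Big)^{1/40}\le q^{-\eta/50}.$$
Since $n\le C_1\log q$, there is $c_0>0$ such that $\gamma_q<c_0$ implies $\lambda^{2n}\ge q^{-\eta/100}$. In that case $a^2\le q^{-\eta/100}$.

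*Conclusion.* Decrease $c_0$ to cover Case 1. By (14), every large $q$ satisfies one of the following:

1. $\gamma_q\ge c_0$;
2. $\gamma_q=\gamma_M$ for a proper divisor $M$ of $q$;
3. $\gamma_q\ge(1-q^{-\eta/100})\gamma_r$ for a divisor $r\le\sqrt q$.

Iterate until the first alternative holds or the modulus is bounded. The finitely many bounded moduli have positive gaps. The product of the factors lost along the way is at least
$$\prod_{j\ge0}\big(1-2^{-2^j\eta/100}\big)>0 .$$
Hence $\inf_q\gamma_q>0$. ∎
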